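\documentclass{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\di}{\partial}
\numberwithin{equation}{section}

\begin{document}
\title[Two converse theorems for the Oka property]
{The Oka property follows from the homotopy principle on compact
manifolds and passes to fibers of bundles}
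\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact complex manifold $Y$ is an Oka manifold as soon
as every continuous map from a Stein manifold to $Y$ is homotopic to a
holomorphic one. For projective manifolds this gives the converse of
Gromov's Oka principle. We also prove that the total space of an
arbitrary holomorphic fiber bundle is Oka if and only if its base and
its fiber are Oka, which solves a problem of Forstneri\v c.
\end{abstract}

\maketitle

\section*{INTRODUCTION}
A complex manifold $Y$ is said to satisfy the {\em homotopy principle}
if each continuous map from a Stein manifold to $Y$ is homotopic to a
holomorphic map. Grauert \cite{Ga} established it for complex
homogeneous manifolds, and Gromov \cite{Gr} for manifolds with a
dominating spray. Forstneri\v c \cite{F1} derived it from the
{\em convex approximation property} (CAP): for every $n$, holomorphic
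maps to $Y$ from a neighborhood of a compact convex set $K\subset\C^n$
are uniform limits on $K$ of entire maps $\C^n\to Y$. Manifolds with CAP
are called {\em Oka manifolds}.

The main theorem of \cite{F1} identifies CAP with the homotopy principle
{\em with approximation}. The homotopy principle alone is a statement
about homotopy classes, and it gives no control of the holomorphic map at
any point. It holds, for instance, for the disc. Our first result is that
for compact targets it nevertheless forces Runge approximation.

\begin{theorem}\label{TA}
A compact complex manifold satisfies the homotopy principle if and only
if it is an Oka manifold.
\end{theorem}

The closest earlier result is due to Campana and Winkelmann \cite{CW}.
They showed that a projective manifold satisfying the homotopy principle
is special in Campana's sense, and they discussed whether it must carry a
dominating spray. Theorem \ref{TA} requires no projectivity, no K\"ahler
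metric and no condition on the fundamental group. In the projective case
it does yield a spray (corollary \ref{C}).

Our second result is the converse of another theorem in \cite{F1}, by
which a holomorphic fiber bundle with Oka base and Oka fiber has Oka
total space.

\begin{theorem}\label{TB}
If the total space of a holomorphic fiber bundle is an Oka manifold,
then so are the fiber and the base.
\end{theorem}

This answers problem 6.5 in \cite{F1}. The assertion about the base is
contained in the recent theorem of An, Du, Guo, Wang and Xie
\cite{ADGWX} that holomorphic images of Oka manifolds are Oka; we give a
different proof. The new assertion concerns the fiber. When the
structure group is a complex Lie group, one pulls the bundle back to
$\C^n$ and trivializes it by Grauert's theorem. In general this is
impossible, since there are bundles over $\C$ with fiber $\C^2$ whose
total space is not even Stein \cite{De}. We prove two substitutes for
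Grauert's theorem which hold for every fiber and every structure group
(theorems \ref{Ttransfer} and \ref{Tsection}).

To prove theorem \ref{TA} we complexify a triangulation of $Y$, replacing
each simplex by its complex affine span, and we apply the homotopy
principle to a Stein neighborhood of the resulting variety. A degree
argument then shows that finitely many entire maps cover $Y$. This
argument is short because its last step is supplied by the deep
dominability criterion of \cite{ADGWX} (theorem \ref{Tquoted} below),
which builds on \cite{OAI}. Complex affine simplices were brought into
Oka theory by L\'arusson \cite{La}, who proved in the opposite direction
that they capture the homotopy type of an Oka manifold.

The proof of theorem \ref{TB} is independent of \cite{ADGWX}. We move a
section from one local trivialization to the next using only the
directions in which the fiber has holomorphic families of automorphisms.
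The corresponding vector fields need not be complete, but long products
of automorphisms close to the identity replace their flows. This device
comes from Anders\'en--Lempert theory \cite{AL}; compare \cite{FL1}, and
the discs of growing radius in \cite{ADGWX}. The pieces are joined by the
splitting lemma of \cite{F1}, in an induction on dimension which goes
back to Cartan and Gromov. Gluing along a coherent sheaf also appears in
\cite{FR} and \cite{St}.

\section{The main results}
A map is called holomorphic on a compact set if it is defined and
holomorphic near that set. We write CAP$_n$ for the convex approximation
property restricted to compact convex subsets of $\C^n$.

Let $T$ be a finite simplicial complex with vertices $1,\ldots,\nu$. We
realize it as a subcomplex $|T|$ of the standard simplex in the hyperplane
$H=\{w\in\C^\nu\colon w_1+\cdots+w_\nu=1\}$. The complex affine span of a
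simplex $\sigma\in T$ is
\[
 A_\sigma=\{w\in H\colon w_j=0\ \text{for all}\ j\notin\sigma\}.
\]
Consider the open polynomial polyhedron
\begin{equation}\label{XT}
 X_T=\Bigl\{w\in H\colon \prod_{j\in\tau}|w_j|<(2\nu)^{-|\tau|}
 \ \text{whenever}\ \emptyset\ne\tau\subset\{1,\ldots,\nu\},\
 \tau\notin T\Bigr\}.
\end{equation}
It is a Stein manifold and it contains every $A_\sigma$. For $w\in X_T$
the set $\{j\colon |w_j|>1/(2\nu)\}$ is nonempty since $\sum w_j=1$, and
it is a simplex of $T$ by (\ref{XT}). Hence
\[
 r(w)_j=\frac{\max\{|w_j|-1/(2\nu),0\}}{\sum_i\max\{|w_i|-1/(2\nu),0\}}
\]
defines a continuous map $r\colon X_T\to|T|$. It takes each simplex into
itself, so its restriction to $|T|$ is homotopic to the identity.

\begin{theorem}\label{Tcompact}
Let $Y$ be a compact connected complex manifold of dimension $n\ge1$, and
let $h\colon|T|\to Y$ be a triangulation. The following are equivalent.
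\begin{itemize}
\item[(a)] $Y$ is an Oka manifold.
\item[(b)] $Y$ satisfies the homotopy principle.
\item[(c)] The map $h\circ r\colon X_T\to Y$ is homotopic to a holomorphic map.
\item[(d)] For some finite complex $T'$ there is a continuous map
$|T'|\to Y$, nonzero on $H_{2n}(\,\cdot\,;\Z)$, whose restriction to
each simplex $\sigma$ extends to a holomorphic map $A_\sigma\to Y$.
\end{itemize}
\end{theorem}

Thus one homotopy class of maps from one Stein manifold decides the Oka
property of $Y$. By \cite{F2}, a holomorphic map in this class implies
the full parametric Oka principle, with approximation and interpolation,
for maps from all Stein manifolds to $Y$.

A {\em dominating spray} on $Y$ is a holomorphic map $s\colon E\to Y$,
defined on a holomorphic vector bundle over $Y$, such that $s(0_y)=y$ and
$s|_{E_y}$ is a submersion at $0_y$ for every $y\in Y$.

\begin{corollary}\label{C}
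A projective manifold satisfies the homotopy principle if and only if it
has a dominating spray.
\end{corollary}

\begin{proof}
A dominating spray implies the homotopy principle by \cite{Gr}.
Conversely, the manifold is Oka by theorem \ref{Tcompact}, and every
projective Oka manifold has a dominating spray by a theorem of
Forstneri\v c and L\'arusson \cite{FL2}.
\end{proof}

We turn to fiber bundles. By this we mean holomorphically locally trivial
maps with nonempty fiber; nothing is assumed about the structure group.
Theorem \ref{TB} holds in each source dimension separately.

\begin{theorem}\label{Tbundle}
Let $\pi\colon Y\to Y_0$ be a holomorphic fiber bundle with fiber $F$.
If $Y$ satisfies ${\rm CAP}_n$, then so do $F$ and $Y_0$. In particular,
$Y$ is Oka if and only if $F$ and $Y_0$ are Oka.
\end{theorem}

It is deduced from the next two results, in which $F$ is an arbitrary
complex manifold.

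\begin{theorem}\label{Ttransfer}
Let $\pi\colon Y\to Y_0$ be a holomorphic fiber bundle with fiber $F$,
and let $\rho\colon\pi^{-1}(U)\to F$ be the projection given by a
trivialization over an open set $U\subset Y_0$. Let $Q\subset\C^n$ be
compact and convex, let $\ell$ be a real affine function which is negative
at some point of $Q$, and set $K=Q\cap\{\ell\le0\}$. If $G\colon Q\to Y$
is holomorphic and $G(K)\subset\pi^{-1}(U)$, then $\rho\circ G$ is a
uniform limit on $K$ of holomorphic maps $Q\to F$.
\end{theorem}

\begin{theorem}\label{Tsection}
Every holomorphic fiber bundle over a contractible Stein manifold has a
holomorphic section.
\end{theorem}

Finally we state the criterion used for theorem \ref{Tcompact}. An
$n$-dimensional manifold $Y$ is {\em dominable at} $y$ if there is a
holomorphic map $\C^n\to Y$ which takes $0$ to $y$ and has rank $n$ at $0$.

\begin{theorem}[An, Du, Guo, Wang and Xie {\cite[\S1]{ADGWX}}]\label{Tquoted}
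Let $Y$ be a complex manifold of dimension $n\ge1$, and let $E\subset Y$
be a set, not necessarily closed, of zero $(2n-1)$-dimensional Hausdorff
measure. If $Y$ is dominable at every point of $Y\setminus E$, then $Y$
is Oka.
\end{theorem}

{\em Organization of the paper.}
Theorem \ref{Tcompact}, which contains theorem \ref{TA}, is proved in \S2.
The approximation and gluing lemmas are in \S3, and they are applied in
\S4 to prove theorem \ref{Ttransfer}. Theorems \ref{Tsection} and
\ref{Tbundle} follow in \S5. In \S6 we examine the hypotheses and pose two
problems.

\section{Proof of theorem \ref{Tcompact}}
The implication (a)$\Rightarrow$(b) is theorem 0.1 in \cite{F1}, and
(b)$\Rightarrow$(c) holds because $X_T$ is Stein.

Assume (c), and let $f\colon X_T\to Y$ be a holomorphic map homotopic to
$h\circ r$. Its restriction to $|T|$ is homotopic to the homeomorphism
$h$, so it is nonzero on $H_{2n}$. As $A_\sigma\subset X_T$ for every
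$\sigma\in T$, we obtain (d).

Assume (d), and denote the extensions by $f_\sigma\colon A_\sigma\to Y$.
The map $|T'|\to Y$ is surjective, because $H_{2n}(Y\setminus\{y\};\Z)=0$
for every $y\in Y$. Consequently
\[
 Y=\bigcup_{\sigma\in T'}f_\sigma(A_\sigma).
\]
Let $Z_\sigma\subset A_\sigma$ be the analytic set where $df_\sigma$ has
rank less than $n$. It is a countable union of locally closed complex
submanifolds, on each of which the restriction of $f_\sigma$ has constant
rank less than $n$. By the rank theorem the set
$E=\bigcup_\sigma f_\sigma(Z_\sigma)$ lies in a countable union of
locally closed complex submanifolds of $Y$ of dimension at most $n-1$.
Hence its $(2n-1)$-dimensional Hausdorff measure is zero.

Each $y\in Y\setminus E$ equals $f_\sigma(w)$ for some $\sigma$ and some
point $w$ at which $df_\sigma$ has rank $n$. Restricting $f_\sigma$ to a
suitable affine $n$-plane through $w$, we see that $Y$ is dominable at
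$y$. Theorem \ref{Tquoted} gives (a). \qed

\section{A gluing lemma for families of automorphisms}
Fix a complex manifold $F$. A {\em family} on a complex manifold $P$ is a
holomorphic map $g\colon P\times F\to F$ such that $g(b)=g(b,\cdot)$
belongs to $\Aut F$ for all $b\in P$. Products and inverses of families
are families, and so are the transition maps of a bundle with fiber $F$.

Let $\g$ be the set of vector fields $g'(0)$, where $g$ is a family on a
disc about $0\in\C$ with $g(0)=\id$. It is a complex vector space,
invariant under $\Aut F$. For a holomorphic map $f\colon X\to F$ let
\[
 \cG_f\subset \cO(f^*TF)
\]
be the $\cO_X$-submodule generated by the sections $\theta\circ f$,
$\theta\in\g$. We use two standard facts \cite{GR}. A subsheaf of a
coherent sheaf which is generated by global sections is coherent, and near
a compact set finitely many of these sections generate it. Moreover, the
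sections of a coherent subsheaf are closed under locally uniform limits.

\begin{lemma}\label{Lder}
If $g$ is a family on an open set $P\subset\C^q$, then each
$\di g/\di b_j$ is a section of $\cG_g$.
\end{lemma}

\begin{proof}
For every $b\in P$ the field $\Theta(b)=\di_{b_j}g(b)\circ g(b)^{-1}$ lies
in $\g$, as one sees from the family $h\mapsto g(b+he_j)g(b)^{-1}$. By
Cauchy's formula, the Taylor coefficients of $\Theta$ in $b$ are locally
uniform limits of elements of $\g$, so they are sections of $\cG_{\id}$.
The partial sums of the Taylor series, and hence also $\Theta$, are then
sections of $\cG_{\mathrm{pr}}$, where $\mathrm{pr}\colon P\times F\to F$
is the projection. Compose with $(b,y)\mapsto(b,g(b)y)$.
\end{proof}

Given a compact set $L\subset F$, choose $\theta_1,\ldots,\theta_m\in\g$
which generate $\cG_{\id}$ near $L$, and families $g_j$ with $g_j(0)=\id$
and $g_j'(0)=\theta_j$. We write $\theta(y)a=\sum a_j\theta_j(y)$ for
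$a\in\C^m$. The family
\[
 S(v)=g_1(v_1)\cdots g_m(v_m),
\]
defined on a small ball $\B\subset\C^m$ centered at $0$, will be called a
{\em generating family} for $L$.

\begin{lemma}\label{Llift}
Let $X\subset\C^N$ be compact and convex, and let $f\colon X\to F$ be
holomorphic with $f(X)\subset L$.
\begin{itemize}
\item[(i)] There is a holomorphic $m\times m$ matrix $M(x,v)$ near
$X\times\{0\}$ such that $M(x,0)=I$ and
\[
 \di_v\bigl(S(v)f(x)\bigr)=\theta\bigl(S(v)f(x)\bigr)M(x,v).
\]
\item[(ii)] There is a holomorphic map $\mu(x,v,w)$ near
$X\times\{0\}\times\{0\}$ such that $\mu(x,v,0)=v$ and
\[
 S(w)S(v)f(x)=S\bigl(\mu(x,v,w)\bigr)f(x).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $\Theta_j(v)=\di_{v_j}S(v)\circ S(v)^{-1}$. By lemma \ref{Lder},
near each point of $\{0\}\times L$ we have
$\Theta_j=\sum_i c_{ij}(v,y)\theta_i$ with holomorphic $c_{ij}$. Since
$\Theta_j(0)=\theta_j$,
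\[
 \Theta_j-\theta_j=\sum_i\bigl(c_{ij}(v,y)-c_{ij}(0,y)\bigr)\theta_i.
\]
Thus $\di_{v_j}(S(v)f)-\theta_j(S(v)f)$ is, near $X\times\{0\}$, a section
of the sheaf generated by the sections $v_l\,\theta_i(S(v)f)$. Cartan's
theorem B on a convex neighborhood gives global coefficients.

(ii) Apply (i) to the map $(x,v)\mapsto S(v)f(x)$ on $X\times\{0\}$, and
call the resulting matrix $M'(x,v,w)$. The path $y(h)=S(hw)S(v)f(x)$ solves
$\dot y=\theta(y)M'(x,v,hw)w$. For small $v,w$ the equation
\[
 \dot\mu=M(x,\mu)^{-1}M'(x,v,hw)w,\qquad \mu(0)=v,
\]
has a solution for $0\le h\le1$ which is holomorphic in $(x,v,w)$. By (i)
the path $S(\mu(h))f(x)$ solves the same initial value problem as $y(h)$.
So the two paths coincide, and we take $\mu(1)$.
\end{proof}

From now on the source variable is $x=(z,t)\in\C^n\times\C^k$, and
$\lambda$ denotes either the constant $1$ or the coordinate $t_1$. The
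second choice will keep our maps unchanged on $\{t_1=0\}$.

\begin{definition}
A holomorphic map $f(z,t)$ with values in $F$ is {\em $\lambda$-admissible}
if it has locally the form
\[
 f(z,t)=g\bigl(\lambda\,c(z,t)\bigr)\varphi(z),
\]
where $g$ is a family on an open subset of some $\C^q$, and $c,\varphi$ are
holomorphic. A {\em $\lambda$-word} is a product
\[
 W(x)=S_1(\lambda c_1(x))\cdots S_q(\lambda c_q(x)),
\]
where the $S_j$ are generating families, the $c_j$ are holomorphic, and
$\lambda c_j$ takes values in the ball on which $S_j$ is defined. For
$u\in[0,1]$ we let $W^u$ be the word obtained by replacing each $c_j$
with $uc_j$.
\end{definition}

Auxiliary variables, such as $u$, are counted among the $t$-variables.
If $f$ is $\lambda$-admissible, so are $Wf$ and $W^uf$. A $\lambda$-word
is the identity where $\lambda=0$.

\begin{lemma}\label{Lrunge}
Let $C\subset B$ be compact convex sets in $\C^n\times\C^k$, and let
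$(x,u)\mapsto f_u(x)$ be $\lambda$-admissible on $C\times[0,1]$. Let $S$ be
a generating family for a compact set containing the image of
$C\times[0,1]$. Then $C$ has a neighborhood $V$ with the following
property. For every $\epsilon>0$ there are a $\lambda$-word $W$ on
$B\cup V$ and a holomorphic map $w\colon V\to\C^m$ such that
\[
 Wf_0=S(\lambda w)f_1\quad\text{and}\quad |w|<\epsilon\quad\text{on}\ V.
\]
\end{lemma}

\begin{proof}
Locally $S(v)f_u(x)=S(v)g(\lambda c(x,u))\varphi(z)$, and $\lambda$ does
not depend on $u$. Lemma \ref{Lder}, applied to the family
$(v,b)\mapsto S(v)g(b)$, and Cartan's theorem B give a holomorphic map
$R(x,u,v)$ near $C\times[0,1]\times\{0\}$ with
\begin{equation}\label{R}
 \di_u\bigl(S(v)f_u(x)\bigr)=\lambda\,\theta\bigl(S(v)f_u(x)\bigr)R(x,u,v).
\end{equation}
Let $M(x,u,v)$ and $M'(x,u,v,v')$ be the matrices given by lemma
\ref{Llift}(i) for the maps $f_u(x)$ and $S(v)f_u(x)$. Choose a bounded
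convex open set $V\supset C$ and $\eta>0$ such that these identities hold,
and $M$ is invertible, near the set where $x\in\overline V$, $u\in[0,1]$
and $|v|,|v'|\le\eta$.

Let $p(x,u)$ be a polynomial map which approximates $a(x,u)=R(x,u,0)$ on
the convex set $\overline V\times[0,1]$. Then take a large integer $q$,
and put $u_j=j/q$ and $p_j(x)=p(x,u_j)$. Define $W_0=\id$ and
\[
 W_u=S\bigl((u-u_j)\lambda p_j\bigr)W_{u_j},\qquad u_j\le u\le u_{j+1}.
\]
For large $q$ these are $\lambda$-words near $B\cup\overline V$, however
large $p$ may be on $B$.

Fix $x\in V$. Starting from $v(0)=0$, solve on the successive intervals
$[u_j,u_{j+1}]$ the equation
\begin{equation}\label{ode}
 \dot v=\lambda M(x,u,v)^{-1}\bigl(b(u)-R(x,u,v)\bigr),
\end{equation}
where
\[
 b(u)=M'\bigl(x,u_j,v(u_j),(u-u_j)\lambda p_j\bigr)\,p_j .
\]
Recall that $M'=I$ when its last argument is zero. As long as
$|v|\le\eta$, we therefore have
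\[
 |b(u)-a(x,u)|\le\delta:=\sup_{\overline V\times[0,1]}|p-a|+c_p/q,
\]
with $c_p$ independent of $x$ and $q$. Hence
$|\dot v|\le c|\lambda|(\delta+|v|)$, and Gronwall's inequality gives
\begin{equation}\label{gron}
 |v(u)|\le c'|\lambda|\,\delta ,
\end{equation}
where $c,c'$ are independent of $x$, $p$ and $q$. Choosing first $p$ and
then $q$, we make $\delta$ as small as we wish. The solution then exists
on $[0,1]$, and it is holomorphic in $x\in V$.

We claim that $W_uf_0=S(v(u))f_u$. Suppose that this holds at $u_j$. On
$[u_j,u_{j+1}]$ the left side is
$S((u-u_j)\lambda p_j)S(v(u_j))f_{u_j}$, so it solves
$\dot y=\lambda\theta(y)b(u)$. The right side solves the same equation by
(\ref{R}) and (\ref{ode}). The claim follows by uniqueness and induction
on $j$. Take $W=W_1$ and $w=v(1)/\lambda$. By (\ref{gron}) the map $w$ is
holomorphic on $V$ and $|w|\le c'\delta$.
\end{proof}

We shall use the following case of lemma 2.1 in \cite{F1}. Let $A,B$ be
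compact convex sets in a Euclidean space such that
\begin{equation}\label{pair}
 A\cup B\ \text{is convex},\qquad
 \overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset .
\end{equation}
Let $C=A\cap B$ and let $D\subset\C^m$ be a closed cube centered at $0$.
If $\gamma(x,v)$ is holomorphic and sufficiently close to $v$ on a fixed
neighborhood of $C\times D$, then there are holomorphic maps $\alpha$ on
$A\times D$ and $\beta$ on $B\times D$, as close to $v$ as desired, with
\begin{equation}\label{split}
 \gamma\bigl(x,\beta(x,0)\bigr)=\alpha(x,0)\qquad\text{for $x$ near $C$}.
\end{equation}
(The injectivity in $v$ required in \cite{F1} holds on a smaller
neighborhood by the Cauchy estimates.)

\begin{lemma}\label{Lglue}
Let $A,B\subset\C^n\times\C^k$ be compact convex sets satisfying
{\rm(\ref{pair})}, and let $f_A,f_B$ be $\lambda$-admissible on $A,B$
respectively. Assume that there is a $\lambda$-admissible map $f_u(x)$ on
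$C\times[0,1]$ with $f_0=f_B$ and $f_1=f_A$ near $C=A\cap B$. Then there
are $\lambda$-words $W_A$ on $A$ and $W_B$ on $B$ such that $W_Af_A$ and
$W_Bf_B$ agree near $C$. The resulting $\lambda$-admissible map on
$A\cup B$ can be chosen arbitrarily close to $f_A$ on $A$.
\end{lemma}

\begin{proof}
Let $S$ be a generating family for a compact neighborhood $L$ of the image
of $C\times[0,1]$, and let $\mu$ be given by lemma \ref{Llift}(ii) for
$f_A$ on $C$. If the cube $D$ is small, then
\[
 \widetilde f_u(x,v)=S(u\lambda v)f_u(x)
\]
is $\lambda$-admissible on $C\times D\times[0,1]$ and has values in $L$.
Apply lemma \ref{Lrunge} to it and to the sets $C\times D\subset B\times D$.
We obtain a $\lambda$-word $W(x,v)$ on $B\times D$ and an arbitrarily
small map $w(x,v)$ such that, on a fixed neighborhood of $C\times D$,
\begin{equation}\label{trans}
 W(x,v)f_B(x)=S(\lambda w)S(\lambda v)f_A(x)
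 =S\bigl(\lambda\gamma(x,v)\bigr)f_A(x).
\end{equation}
Here $\lambda\gamma=\mu(x,\lambda v,\lambda w)$, that is,
\[
 \gamma(x,v)=v+\int_0^1\di_w\mu(x,\lambda v,h\lambda w)\,w\,dh .
\]
This map is as close to $v$ as we wish, so there are $\alpha,\beta$
satisfying (\ref{split}). By (\ref{trans}) the words
$W_A(x)=S(\lambda\alpha(x,0))$ and $W_B(x)=W(x,\beta(x,0))$ have the
required property. The last assertion holds since $\alpha(x,0)$ is small.
\end{proof}

\section{Proof of theorem \ref{Ttransfer}}
Write $\varphi=\rho\circ G$; this map is holomorphic near $K$. We may
assume that $\ell$ is positive somewhere on $Q$. Complete $\ell_1=\ell$ to
a system $\ell_1,\ldots,\ell_{2n}$ of real affine coordinates on $\C^n$.
Put $Q^+=Q\cap\{\ell\ge0\}$ and
\[
 \Sigma_k=\{(z,t)\in Q^+\times\R^k\colon t_j=\ell_j(z),\ j=1,\ldots,k\}
 \subset\C^n\times\C^k .
\]
These are compact convex sets. For $k=2n,\ldots,1$ we shall prove:

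\smallskip
\noindent $(\mathrm P_k)$\ {\em There is a $t_1$-admissible map $f$ from a
neighborhood of $\Sigma_k$ to $F$ such that $f(z,t)=\varphi(z)$ whenever
$t_1=0$.}
\smallskip

One may think of the map in $(\mathrm P_{2n})$ as a real analytic family
of germs of maps to $F$, one at each point of $Q^+$. We construct it in
Step 1, and then remove the parameters one at a time.

{\em Step 1: Proof of $(\mathrm P_{2n})$.}
Let $\cH$ be the sheaf of holomorphic vector fields on $Y$ whose
$F$-component, in a local trivialization $U'\times F$, is a section of
$\cG_{\mathrm{pr}}$. This condition is independent of the trivialization.
Indeed, if $g$ is a transition family and $g_1$ is a family defining an
element $\theta\in\g$, apply lemma \ref{Lder} to
$(b,h)\mapsto g(b)g_1(h)$ at $h=0$. It shows that the transition map takes
both $\theta$ and the horizontal coordinate fields to fields which satisfy
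the condition. Thus $\cH$ is a coherent subsheaf of the tangent sheaf.

We first deform $G|_{Q^+}$ smoothly into $\pi^{-1}(U)$. Pick $o\in Q$ with
$\ell(o)<0$, and set
\[
 \beta(z,s)=\pi\circ G\Bigl(z+s\,\ell(z)\,\frac{o-z}{\ell(z)-\ell(o)}\Bigr),
 \qquad 0\le s\le1,
\]
for $z$ near $Q^+$. When $z\in Q^+$, the argument of $G$ runs along a
segment in $Q$ which ends in $K$. So $\beta(z,1)\in U$. Also,
$\di_s\beta$ is $\ell(z)$ times a smooth vector field along $\beta$.

Take a smooth partition of unity $\psi_1,\ldots,\psi_d$ near $Q^+$ with
small supports, and a large integer $q$. Let $\chi_1,\ldots,\chi_{dq}$ be
the list $\psi_1/q,\ldots,\psi_d/q$ repeated $q$ times, and put
$s_i=\chi_1+\cdots+\chi_i$, $s_0=0$. If $\chi_i$ belongs to the $l$-th
repetition, then $(l-1)/q\le s_{i-1}\le s_i\le l/q$. We may therefore
assume that the points $\beta(z,s)$ with $z\in\operatorname{supp}\chi_i$
and $s_{i-1}(z)\le s\le s_i(z)$ lie in a single open set $U_i$ over which
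the bundle is trivial.

Divide the time interval $0\le u\le1$ into $dq$ parts. During the $i$-th
part let $s=s_{i-1}(z)+\kappa_i(u)\chi_i(z)$, where $\kappa_i$ increases
smoothly from $0$ to $1$ and is constant near the ends. Starting from
$G(z)$, lift the path $\beta(z,s)$ by keeping the $F$-component constant
in the trivialization over $U_i$. For $z\notin\operatorname{supp}\chi_i$
the lift stays at rest. This gives a smooth map $\sigma_0(z,u)\in Y$ near
$Q^+\times[0,1]$ such that
\[
 \sigma_0(z,0)=G(z),\qquad \sigma_0(z,1)\in\pi^{-1}(U).
\]
Locally, $\di_u\sigma_0$ is $\ell(z)$ times a combination, with smooth
coefficients, of sections of $\cH$ evaluated at $\sigma_0$.

Next we make this deformation holomorphic. The graph
\[
 \{(z,t,u,\sigma_0(z,u))\colon (z,t)\in\Sigma_{2n},\ u\in[0,1]\}
 \subset\C^n\times\C^{2n}\times\C\times Y
\]
is a compact subset of a smooth submanifold which is a graph over an open
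set of real $(t,u)$, and is therefore totally real. So it has a Stein
neighborhood $\Omega$ (see \cite[\S3.5]{F3}). By Cartan's theorem A, the
sheaf of vector fields in the $Y$-direction generated on $\Omega$ by $\cH$
has finitely many global sections $\xi_i$ which generate it near the
graph. A partition of unity on $\Sigma_{2n}\times[0,1]$ gives continuous
functions $a_i(t,u)$ with
\[
 \di_u\sigma_0=t_1\sum_i a_i(t,u)\,\xi_i(z,t,u,\sigma_0).
\]
Approximate the $a_i$ uniformly by polynomials $p_i$ in $(t,u)$, and solve
\begin{equation}\label{sigma}
 \di_u\sigma=t_1\sum_i p_i(t,u)\,\xi_i(z,t,u,\sigma),\qquad
 \sigma(z,t,0)=G(z).
\end{equation}
If the approximation is good, then for $x=(z,t)\in\Sigma_{2n}$ the solution
exists on $[0,1]$ and stays close to $\sigma_0$. Hence $\sigma$ is
holomorphic near $\Sigma_{2n}\times[0,1]$, and we can define
\[
 f(x)=\rho\bigl(\sigma(x,1)\bigr)
\]
near $\Sigma_{2n}$. When $t_1=0$ we have $\sigma=G(z)$, and so $f=\varphi(z)$.

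It remains to check that $f$ is $t_1$-admissible near a point
$x_0\in\Sigma_{2n}$. Fix $u_0\in[0,1]$, and let $y(x,u)$ be the
$F$-component of $\sigma$ in a trivialization near $\sigma(x_0,u_0)$. Take
a generating family $S$ for the point $y(x_0,u_0)$. By (\ref{sigma}),
$\di_uy=t_1\theta(y)b(x,u)$ with $b$ holomorphic near $(x_0,u_0)$. Let $M$
be the matrix of lemma \ref{Llift}(i) for $y(\cdot,u_0)$, and solve
\[
 \di_uv=t_1M(x,v)^{-1}b(x,u),\qquad v(x,u_0)=0 .
\]
Then $v=t_1c(x,u)$ with $c$ holomorphic, and by uniqueness
\begin{equation}\label{local}
 y(x,u)=S\bigl(t_1c(x,u)\bigr)\,y(x,u_0)\qquad\text{near}\ (x_0,u_0).
\end{equation}
By compactness of $[0,1]$, we pass from the $F$-component of $G(z)$ to
$f(x)$ by finitely many operations of two kinds: the automorphisms in
(\ref{local}) or their inverses, and changes of trivialization. Each is a
family evaluated at a holomorphic function of $x$. If $t_1\ne0$ at $x_0$,
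every such function is locally divisible by $t_1$. If $t_1=0$ at $x_0$,
then $\sigma(x_0,\cdot)$ is a constant path in $\pi^{-1}(U)$, and no change
of trivialization is needed. In both cases $f$ is $t_1$-admissible near
$x_0$.

{\em Step 2: $(\mathrm P_k)$ implies $(\mathrm P_{k-1})$ for $k\ge2$.}
Let $f$ be as in $(\mathrm P_k)$, and let $f^\tau$ denote its restriction
to $\{t_k=\tau\}$. Choose $\epsilon>0$ such that the domain of $f$
contains the set
\[
 \{(z,t,\tau)\colon (z,t)\in\Sigma_{k-1},\ \tau\in\R,\
 |\ell_k(z)-\tau|\le2\epsilon\}.
\]
Put $\tau_i=\min_{Q^+}\ell_k+i\epsilon$ and
\begin{gather*}
 A_i=\Sigma_{k-1}\cap\{\ell_k\le\tau_{i+1}\},\qquad
 C_i=\Sigma_{k-1}\cap\{\tau_i\le\ell_k\le\tau_{i+1}\},\\
 B_i=C_i\cup C_{i+1}.
\end{gather*}
The pair $(A_i,B_i)$ satisfies (\ref{pair}), its intersection is $C_i$,
and its union is $A_{i+1}$.

We construct $t_1$-admissible maps $h_i$ on $A_i$ such that $h_i=\varphi$
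for $t_1=0$, and $h_i=W_if^{\tau_i}$ near $C_i$ for some $t_1$-word $W_i$.
Begin with $h_0=f^{\tau_0}$. Given $h_i$, the map
\begin{equation}\label{homotopy}
 (x,u)\longmapsto W_i^u(x)\,f^{\,\tau_{i+1}-u\epsilon}(x)
\end{equation}
is $t_1$-admissible on $C_i\times[0,1]$. It equals $f^{\tau_{i+1}}$ at
$u=0$ and $h_i$ at $u=1$. Lemma \ref{Lglue} glues $h_i$ on $A_i$ and
$f^{\tau_{i+1}}$ on $B_i$ into a $t_1$-admissible map $h_{i+1}$ on
$A_{i+1}$. Near $B_i\supset C_{i+1}$ it is obtained from $f^{\tau_{i+1}}$
by applying a $t_1$-word. Since $t_1$-words are trivial on $\{t_1=0\}$, it
equals $\varphi$ there. After finitely many steps $A_i=\Sigma_{k-1}$, which
proves $(\mathrm P_{k-1})$.

{\em Step 3: Removing the last parameter.}
Let $f$ be as in $(\mathrm P_1)$; in particular it is $1$-admissible. We
repeat Step 2 with $k=1$ and $\lambda=1$. Now $\tau_i=i\epsilon$, and we
take
\[
 A_i=Q\cap\{\ell\le\tau_{i+1}\},\qquad
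 C_i=Q\cap\{\tau_i\le\ell\le\tau_{i+1}\},\qquad B_i=C_i\cup C_{i+1}.
\]
For small $\epsilon$ the map $h_0=\varphi$ is holomorphic on $A_0$, and
by $(\mathrm P_1)$ it equals $f^0$ near $C_0$. Using (\ref{homotopy}) and
lemma \ref{Lglue} as before, we obtain holomorphic maps
$h_i\colon A_i\to F$, with $h_{i+1}$ as close as we wish to $h_i$ on
$A_i\supset K$. The last of these finitely many maps is holomorphic on $Q$
and approximates $\varphi$ on $K$. \qed

\section{Proof of theorems \ref{Tsection} and \ref{Tbundle}}
To verify CAP$_n$ it is enough to approximate by maps holomorphic on an
arbitrarily large cube. An entire map is then obtained by induction over an
exhausting sequence of cubes, using a complete metric on the target.

\begin{proof}[Proof of theorem \ref{Tsection}]
Let $E\to X$ be the bundle and $F$ its fiber. Let $\Gamma\subset\Aut F$ be
the group generated by the values of all families on connected manifolds
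which take the value $\id$. It is a normal subgroup, and every family on
a connected manifold is constant modulo $\Gamma$. Fix an orbit
$O\subset F$ of $\Gamma$.

We first make $O$ a complex manifold. As $\g$ is invariant, the space
$\g(y)=\{\theta(y)\colon\theta\in\g\}$ has the same dimension $d$ at all
$y\in O$. For $y\in O$ choose families $g_1,\ldots,g_d$ through the identity
whose vector fields give a basis of $\g(y)$. The map
\[
 \iota_y(v)=g_1(v_1)\cdots g_d(v_d)\,y
\]
embeds a small ball of $\C^d$ onto a submanifold $P_y\subset O$ of $F$.
The tangent space of $P_y$ at any point $y'$ is contained in $\g(y')$, so
it equals $\g(y')$. Thus all fields in $\g$ are tangent to $P_y$.

Suppose that $g$ is a family, $y''\in F$, and $g(b_0)y''\in P_y$. By lemma
\ref{Lder}, along each short ray from $b_0$ the map $b\mapsto g(b)y''$ is
an integral curve of a time dependent combination of finitely many fields
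in $\g$, with uniformly bounded coefficients. Hence it takes a
neighborhood of $b_0$ into $P_y$. It follows that the $\iota_y$ are
compatible charts on $O$, and that families with values in $\Gamma$ act
holomorphically on $O$. The manifold $O$ is connected and injectively
immersed in $F$. It inherits a Riemannian metric, so it is second countable.

Next, $O$ is Oka. Let $\varphi\colon K\to O$ be holomorphic on a compact
convex set, and fix $z_0\in K$. The form of the charts shows that
$f_u(z)=\varphi(z_0+u(z-z_0))$ is $1$-admissible on $K\times[0,1]$. For any
cube $B\supset K$, lemma \ref{Lrunge} gives a word $W$ on $B$ with
\[
 W(z)\varphi(z_0)=S(w(z))\varphi(z)\qquad\text{near}\ K,
\]
where $w$ is arbitrarily small. The left side is a holomorphic map
$B\to O$. It approximates $\varphi$ on $K$ in the topology of $O$, because
$S$ acts holomorphically on $O$.

Finally, the transition families of $E$ define a locally constant cocycle
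with values in $\Aut F/\Gamma$. It is trivial since $X$ is simply
connected. After composing the local trivializations with constant
automorphisms, all transition families have values in $\Gamma$. They then
define a holomorphic fiber bundle over $X$ with fiber $O$, which maps
holomorphically to $E$ over $X$. This bundle has a continuous section
because $X$ is contractible. As its fiber satisfies CAP, it has a
holomorphic section by theorem 1.2 in \cite{F1}.
\end{proof}

\begin{proof}[Proof of theorem \ref{Tbundle}]
Assume that $Y$ satisfies CAP$_n$.

{\em The fiber.} Identify $F$ with the fiber over a point of a trivializing
open set $U$, so that $\rho\colon\pi^{-1}(U)\to F$ is a retraction. Let
$K=Q\cap\{\ell\le0\}$ be as in theorem \ref{Ttransfer}, and let
$\varphi\colon K\to F$ be holomorphic. Approximate $\varphi$ on $K$ by an
entire map $G\colon\C^n\to Y$. Then $G(K)\subset\pi^{-1}(U)$, and
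$\rho\circ G$ is close to $\varphi$ on $K$. By theorem \ref{Ttransfer},
$\varphi$ is a uniform limit on $K$ of holomorphic maps $Q\to F$.

An arbitrary compact convex set may be enlarged, within the domain of the
given map, to a convex polyhedron with nonempty interior. This polyhedron
is the intersection of any sufficiently large cube with finitely many
half-spaces. Removing these one at a time and applying the previous
paragraph, we get an approximating map on the cube. Thus $F$ satisfies
CAP$_n$.

{\em The base.} Let $\varphi\colon X\to Y_0$ be holomorphic on a convex open
neighborhood $X$ of a compact convex set $K\subset\C^n$. By theorem
\ref{Tsection} the bundle $\varphi^*Y\to X$ has a holomorphic section, so
$\varphi$ lifts to a holomorphic map $X\to Y$. Approximate the lift on $K$
by an entire map and compose with $\pi$.

Conversely, if $F$ and $Y_0$ are Oka, then $Y$ is Oka by theorem 1.4 in
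\cite{F1}.
\end{proof}

\section{Discussion, examples and problems}
The paper \cite{F1} ends with four problems. The stabilization of the
properties CAP$_n$ and the sufficiency of approximation on balls follow
from \cite{ADGWX}, and the Oka property of the complement of a ball was
proved by Kusakabe \cite{Ku}. Theorem \ref{TB} settles the fourth problem.
The following examples show the limits of our results.

\begin{example}
Compactness cannot be omitted from theorem \ref{TA}. If $Z$ is Oka and
$\Delta$ is the unit disc, then $\Delta\times Z$ satisfies the homotopy
principle, but it is not Oka by Liouville's theorem.
\end{example}

\begin{example}
In theorem \ref{TA} it is not enough to test Stein manifolds of dimension
less than $\dim Y$. Let $Y\subset\P^{2k+1}$, $k\ge1$, be a Fermat
hypersurface of degree at least $2k+3$. It contains a linear subspace
$\P^k$, and the inclusion $\P^k\to Y$ is $(2k-1)$-connected by the
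Lefschetz theorem. A Stein manifold of dimension less than $2k$ has the
homotopy type of a CW complex of dimension less than $2k$. Hence every
continuous map from it to $Y$ is homotopic to a map into $\P^k$, and so to
a holomorphic map. However, $Y$ is of general type, so it is not dominable
\cite{KO} and not Oka.
\end{example}

\begin{example}
Theorem \ref{TB} fails for surjective submersions. The polynomial
$z+z^2(z-1)^2w$ is a submersion of $\C^2$ onto $\C$, and its fiber over
any $c\ne0,1$ is biholomorphic to the hyperbolic curve
$\C\setminus\{0,1\}$.
\end{example}

We do not know the answers to the following questions.

\begin{problem}
Let $\pi\colon Y\to Y_0$ be a {\em proper} surjective holomorphic
submersion with $Y$ Oka. Is every fiber of $\pi$ an Oka manifold?
\end{problem}

\begin{problem}
Let $Y$ be a noncompact manifold satisfying the homotopy principle. Is
there a holomorphic map from an Oka manifold to $Y$ which has a right
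homotopy inverse?
\end{problem}

\end{document}
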